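# Triangulating semialgebraic sets and computing their homology in expected singly exponential time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider s Gaussian random polynomials of degree at most D in n variables. We triangulate all the semialgebraic sets they define in expected time (nsD)^{O(n)}. The expected number of simplices is at most n^{O(n)}(s√D)^n, which for s ≥ n is optimal up to the factor n^{O(n)}. We compute all integral homology groups of any such set in expected time (nsD)^{O(n³)}. Both results extend to Gaussian perturbations of arbitrary inputs. Earlier singly exponential bounds for homology held only outside an exceptional set of inputs, and did not give a triangulation.

## 1. Introduction

### Previous results

Cylindrical algebraic decomposition triangulates a semialgebraic set, and so computes its homology, in time (sD)^{2^{O(n)}} [BPR]. Whether either task can be done in singly exponential time is a central problem of algorithmic real algebraic geometry [B]. Basu and Karisani call the triangulation problem a "holy grail" of the field [BK]. In the worst case, singly exponential algorithms are known for any fixed number of the lowest homology groups [B, BK].

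For random inputs, the main result is due to Bürgisser, Cucker and Tonelli-Cueto [BCT], building on [CKS, BCL]. They compute the homology of the set defined by a Boolean formula Φ in time |Φ|s^{O(n)}(nDκ)^{O(n²)}, where κ is a condition number. For Gaussian input this is at most

$$|\Phi|\,s^{O(n)}(nD)^{O(n^3)}\quad\text{with probability at least }1-(nsD)^{-n}.\tag{1}$$

Sharper condition-based bounds for algebraic sets appear in [CET2]. The tail estimates for κ have order 1/t, so none of these bounds gives a finite expectation.

Han [H] proposed an adaptive grid, without a bound on the expected cost of computing homology. Cucker, Ergür and Tonelli-Cueto [CET1] bounded the expected cost of the subdivision phase of the Plantinga–Vegter algorithm, for one hypersurface in a box. To my knowledge, no singly exponential bound on expected time was known for either the triangulation or the homology of semialgebraic sets.

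### New results

Let n ≥ 2 and m = n+1. Let f₁,…,f_s be nonzero forms in x₀,…,x_n of degrees d_i ≥ 1, and put D = max(2,d₁,…,d_s). A Boolean formula Φ in the signs of the polynomials f_i(1,x₁,…,x_n) defines a subset of ℝⁿ. It is homeomorphic to

$$X=\{x\in S^n: x_0>0\text{ and }\Phi\text{ holds at }x\}.$$

We use the orthogonally invariant Weyl norm, $\|\sum c_\alpha x^\alpha\|^2=\sum\binom d\alpha^{-1}c_\alpha^2$. The random input is

$$f_i=\bar f_i+\sigma\omega_i,\qquad \|\bar f_i\|\le1,\quad 0<\sigma\le1,$$

where the $\bar f_i$ are arbitrary and the ω_i are independent standard Gaussians for this norm. The *Kostlan model*, used in (1), is the case $\bar f_i=0$, σ = 1.

Time is measured on a real RAM. Arithmetic operations, square roots, comparisons and memory accesses have unit cost, and there is no floor function.

**Theorem 1.** There is a deterministic algorithm that halts almost surely. Whenever it halts, it outputs a simplicial complex 𝒦 whose simplices are labelled by sign vectors. Some homeomorphism |𝒦| → Sⁿ maps each open simplex into the set where (x₀,f₁,…,f_s) has the signs on its label. Moreover:

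- (a) The expected number of simplices is at most $n^{O(n)}(\sigma^{-1}\sum_i\sqrt{d_i})^n$.
- (b) The expected time is at most (nsD)^{O(n)}σ^{−(n+1)}.
- (c) On every input, the time is at most s(nDκ)^{O(n)}.
- (d) In the Kostlan model with s ≥ n and all d_i = D, the smallest such complex has at least 2(s√D/n)ⁿ vertices in expectation.

Homology is computable in time polynomial in the size of a complex [KB]. So (b) and Markov's inequality improve the time in (1) to |Φ|(nsD)^{O(n)}. This does not bound the expected time for homology, because linear algebra takes superlinear time. That requires a separate argument.

**Theorem 2.** A Las Vegas algorithm computes all groups H_j(X;ℤ), including torsion, in expected time |Φ|(nsD)^{O(n³)}σ^{−(n+1)}. For the Betti numbers alone, the algorithm is deterministic.

These theorems settle the average-case and smoothed forms of both problems. The worst-case problems remain open. I do not analyse bit complexity, and the algorithm does not output a formula for the homeomorphism.

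### The idea

Rangarajan and Lew [RL] immerse a plane curve in a triangulation that is not fitted to it. They require an acute angle in each relevant triangle, and compare that triangle's size with the curvature *near that triangle*. These local tests make a piecewise linear curve cross the normals in a consistent sense, and projection along the normals is then a global homeomorphism.

We carry this mechanism over to arrangements in any dimension. Acute triangulations of ℝ^m do not exist for m ≥ 5 [KPP]. We therefore use zero sets of interpolants, and impose the acute angle between smooth and piecewise linear normals.

The locality of the test is what gives a finite expectation. About h^{−n} cubes of side h meet the sphere, and a typical one fails with probability of order h^{n+1}. A count of this kind also underlies [CET1]. Boissonnat and Wintraecken [BW] proved the topological correctness of interpolation on uniformly fine meshes.

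### Conventions

C denotes absolute constants. For a matrix A, put smin(A) = min_{|λ|=1}|Aᵀλ|. We use two standard facts about sets in ℝ^m defined by t polynomials of degree at most d.

- **(F1)** For any Boolean formula, the sum of the Betti numbers is at most (Ct²d)^m [GV]. The proof works over every field.
- **(F2)** For a conjunction of sign conditions, emptiness can be decided in time (td)^{O(m)} [R].

## 2. An acute-angle criterion

Let R ⊂ ℝ^m be a box. For x ∈ R, let P_x be the orthogonal projection onto the direction space of the smallest face of R containing x.

Let u_i and g_i be two finite families of functions, with a distinguished index 0. Assume that u₀ and g₀ are continuous on R, and put

$$W=\{x\in R:u_0(x)g_0(x)\le0\},\qquad L(x)=\{i:u_i(x)g_i(x)\le0\}.$$

Assume that on a neighbourhood of W the u_i are C¹, and the g_i are continuous and affine on the simplices of a finite triangulation.

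**Proposition 3.** Suppose that for every x ∈ W, every m-simplex τ ∋ x and every nonzero λ ∈ ℝ^{L(x)},

$$\Big\langle P_x\sum\lambda_i\nabla u_i(x),\ \sum\lambda_i\nabla g_i|_\tau\Big\rangle>0.\tag{A}$$

Then some homeomorphism H of R preserves every face, maps {g₀=0} onto {u₀=0}, and satisfies sign u_i(H(x)) = sign g_i(x) for all i whenever g₀(x) = 0.

*Proof.* Fix p ∈ W and put L = L(p). By (A), the vectors w_i = P_p∇u_i(p), i ∈ L, are independent. Use coordinates x = p + Σz_iw_i + y, with y orthogonal to all w_i.

The matrix ∂u_L/∂z at p is the Gram matrix of the w_i. By (A), the matrix ∂g_L/∂z has a positive definite quadratic form on each simplex containing p. Choose a small product of closed balls V_p = {|z| ≤ ε, |y| ≤ ε}. Integrating along segments gives α > 0 such that, on V_p,

$$\langle\phi(z,y)-\phi(z',y),\,z-z'\rangle\ge\alpha|z-z'|^2\tag{2}$$

for φ = u_L, for φ = g_L, and hence for their convex combinations. Shrink V_p so that u_ig_i > 0 on it for i ∉ L, and so that it meets only those facet hyperplanes of R that contain p.

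Cover W by the interiors of finitely many such sets V₁,…,V_l. Take a Lipschitz partition of unity χ₀,…,χ_l on ℝ^m, with χ₀ = 0 on W and χ_a compactly supported in int V_a for a ≥ 1. Write u^θ = u + θ(g−u). We pass from θ = 0 to θ = 1 through the functions

$$\theta=(j+\chi_0+\dots+\chi_a)/N,\qquad 0\le j<N,\quad 0\le a\le l.$$

On each V_b, the difference u^θ − u^{j/N} has Lipschitz constant O(1/N). So for large N, every u_L^θ satisfies (2) there with α/2 in place of α. It suffices to construct the homeomorphism for two consecutive functions θ and θ′ = θ + χ_a/N.

If a = 0, take the identity. Indeed, both zero sets in R lie in W, where θ = θ′.

If a ≥ 1, put Ψ_θ(z,y) = (u_L^θ(z,y), y) on V_a. By (2), Ψ_θ and Ψ_θ′ embed the topological ball V_a in ℝ^m. They agree on its boundary, so they have the same image by the Jordan–Brouwer theorem. Thus Ψ_θ^{−1}Ψ_θ′ is a homeomorphism of V_a that extends by the identity.

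This map pulls u_L^θ back to u_L^{θ′}, and the other functions have constant signs on V_a. It moves points parallel to the span of the w_i, so it preserves the faces of R. ∎

## 3. The triangulation algorithm

We use the functions

$$u_0=\tfrac12(|x|^2-1),\qquad u_*=x_0,\qquad u_i=f_i(x)/|x|^{d_i}\quad(1\le i\le s).$$

### 3.1 A local curvature bound

For c ≠ 0 put ĉ = c/|c|. Let A_c be the linear map that fixes c and multiplies c^⊥ by 1/m. For a form f of degree d, define the norm

$$\nu_c(f)=\|f\circ A_c\|.$$

It can be computed in time (nD)^{O(n)}.

Rotate ĉ to e₀ and split f into orthogonal parts f^{(k)} of degree k in x₁,…,x_n. Then ν_c(f)² = Σm^{−2k}‖f^{(k)}‖². The quantities

$$a=f(\hat c),\qquad b=d^{-1/2}\,\mathrm{proj}_{c^\perp}\nabla f(\hat c)$$

are orthonormal coordinates for f^{(0)} and f^{(1)}. Consequently, with ω standard Gaussian,

$$\nu_c(f)\le\|f\|,\qquad |b|\le m\,\nu_c(f),\qquad \mathbb E\,\nu_c(\omega)^2\le(1-m^{-2})^{-n}\le2.\tag{3}$$

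For u = f/|x|^d we have u(c) = a and ∇u(c) = √d·b/|c|.

**Lemma 4.** If |c| ≥ 0.9, the Hessian of u has norm at most 256m²d·ν_c(f) within distance 1/(8m√d) of c.

*Proof.* Put ϱ = 1/(4m√d). For complex ζ with |ζ| ≤ ϱ, write c+ζ = t(ĉ+w) with w·ĉ = 0. Then |t| ≥ 1/2 and |w| ≤ 2ϱ. The function u extends holomorphically as f(ĉ+w)(1+w·w)^{−d/2}.

Every form φ of degree d satisfies |φ(z)| ≤ ‖φ‖|z|^d, by Cauchy–Schwarz. Applying this to f∘A_c gives

$$|f(\hat c+w)|\le\nu_c(f)(1+m^2|w|^2)^{d/2}\le e^{1/8}\nu_c(f).$$

Also |1+w·w|^{d/2} ≥ (35/36)^{1/2}. Hence |u| ≤ 2ν_c(f). Cauchy's estimate on discs of radius ϱ/2 bounds the second directional derivatives by 16ν_c(f)/ϱ². ∎

### 3.2 The test

Consider the closed dyadic subcubes of R₀ = [−2,2]^m. A cube Q of level k has side h = 2^{2−k}. Let c be its centre, and put r = mh and B_Q = {|x−c| ≤ r}. All of Q lies within r/3 of c.

Set r₀ = 1/(40m²√D). The test has three cases.

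1. If ||c|−1| > r, then Q *passes* and is called *empty*.
2. Otherwise, if r > r₀, then Q *fails*.
3. Otherwise put M₀ = M_* = 1, M_i = 256m²d_iν_c(f_i), and v_i = u_i/M_i. Call an index i *active* if |v_i(c)| ≤ r|∇v_i(c)| + r². Let L_Q be the set of active indices. Then Q *passes* if
$$\operatorname{smin}(Dv_{L_Q}(c))\ge5m^2r,$$
and *fails* otherwise.

In case 3, every v_i has Hessian norm at most 1 on B_Q. So inactive functions have no zero in B_Q, and 0 ∈ L_Q. If Q passes in case 3, then |L_Q| ≤ m.

### 3.3 The mesh

Let ℱ be the set of cubes that fail together with all their ancestors. We find it by recursive subdivision, and assume in this section that it is finite.

Split exactly those cubes that meet a member of ℱ of the same level. Then:

> (∗) If a split cube Q meets a cube Q′ of twice its side, then Q′ is split.

Indeed, suppose Q has side h and meets Q″ ∈ ℱ of the same level. The ℓ^∞ distance from Q′ to the parent of Q″ is at most h and is a multiple of 2h. So it is zero.

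By (∗), the split cubes form a tree whose leaves are balanced, as in [BEG]: leaves that meet differ by at most one level. Let ℳ be the set of leaves and k* their maximal level. Every leaf lies in a cube that passes, and |ℳ| ≤ 7^m|ℱ|.

Fix a power of two Λ; for Theorem 1 take Λ = 1. Divide each leaf into Λ^m equal *fine cubes*. These are again balanced.

For x ∈ R₀, let k(x) be the largest level of a fine cube containing x. The *cell* of x is the relatively open face of the level-k(x) grid that contains x. The function k is constant on this cell, because a subdivided cube of that level containing one of its points contains all of them.

Thus the cells partition R₀, and the boundary of a cell is a union of cells. Coning from the centres of the cells, in order of dimension, gives a triangulation 𝒯 with m^{O(m)} simplices per fine cube. Let g_i be the interpolant of u_i on 𝒯. For i ≠ 0 it is needed only near the sphere.

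**Lemma 5.** Suppose v has Hessian norm at most 1 on a fine cube of side η. On each m-simplex of that cube, its interpolant ṽ satisfies

$$|v-\tilde v|\le m\eta^2/4,\qquad|\nabla v-\nabla\tilde v|\le2m^2\eta.$$

*Proof.* Subtract the linear Taylor polynomial at the centre. Then |v| ≤ ε := mη²/8 and |∇v| ≤ √m·η/2. This gives the first bound.

The vertices c₀,…,c_m of the simplex are the centres of a chain of cells of dimensions 0,…,m. By balance, the side length changes at most once along the chain.

Where it does not change, c_j−c_{j−1} points in a new coordinate direction and has length at least η/4. The corresponding partial derivative of ṽ is at most 8ε/η in absolute value.

At the exceptional step, the new component has length η/2 and the earlier components have length η/4. That partial derivative is at most 4mε/η in absolute value. Hence |∇ṽ| ≤ 12mε/η, which gives the second bound. ∎

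Define W and L(x) as in Section 2, with R = R₀. Let x ∈ W lie in a fine cube of side η, and let Q be a passing cube containing the corresponding leaf.

A function with no zero on Q has the same sign there as its interpolant. So Q is not empty, and L := L(x) ⊂ L_Q. In particular, W lies within 2r₀ of the sphere. Since r ≥ mΛη,

$$\operatorname{smin}(Dv_L(x))\ge5m^2r-\sqrt m\,r\ge4m^3\Lambda\eta.\tag{4}$$

By Lemma 5, for every m-simplex τ ∋ x and every λ ∈ ℝ^L,

$$\Big|\sum\lambda_i(\nabla g_i|_\tau-\nabla u_i(x))\Big|\le\frac1{2\Lambda}\Big|\sum\lambda_i\nabla u_i(x)\Big|.\tag{5}$$

Together, (4) and (5) give (A) for R₀.

### 3.4 The output

A *piece* is a nonempty set obtained from an open simplex of 𝒯 by imposing g₀ = 0 and prescribing the signs of the other g_i. The pieces are the open faces of a polytopal complex. Let 𝒦 be its barycentric subdivision. Its simplices are chains of pieces, and we label each chain by the signs of its largest piece. Proposition 3 gives the homeomorphism required in Theorem 1.

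In an m-simplex meeting {g₀=0}, at most m of the g_i vanish anywhere. Including the barycentric coordinates, a piece is therefore determined by the signs of at most 2m+1 affine functions. A chain is determined by its largest piece and by the step at which each function becomes zero. So there are m^{O(m)} chains per fine cube.

To list the pieces, first find their vertices by solving linear systems. A sign vector occurs exactly when it is attained at the barycentre of the vertices compatible with it. Shared faces are identified by sorting. For Λ = 1 we obtain

$$\#\mathcal K\le m^{O(m)}|\mathcal M|,\qquad\text{time}\le s\,(nD)^{O(n)}|\mathcal M|\,(k^*+2)^{O(1)}.\tag{6}$$

Let X′ be the union of the pieces whose signs satisfy Φ and x₀ > 0. Let 𝒦_Φ consist of the chains all of whose pieces lie in X′. Then X′ deformation retracts onto 𝒦_Φ: shrink the barycentric coordinates of the other pieces to zero and renormalise. The same holds inside any closed union E of simplices of 𝒯. We write 𝒦_Φ(E) for the corresponding subcomplex.

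## 4. The expected size of the mesh

**Lemma 6.** Let $f=\bar f+\sigma\omega$ be as in the model, and let Π be an orthogonal projection of rank j ≥ 1 on the space of forms. Then

$$\mathbb P\big(\|\Pi f\|\le\varepsilon\,\nu_c(f)\big)\le(C\varepsilon/\sigma)^j.$$

*Proof.* We may assume ε ≤ 1/2. Put f′ = f − Πf, which is independent of Πf. By (3), the event implies ‖Πf‖ ≤ 2εν_c(f′).

The density of Πf is at most σ^{−j}, and the unit j-ball has volume at most (C/√j)^j. So the probability is at most (Cε/(σ√j))^j·𝔼ν_c(f′)^j. By (3) and the standard comparison of Gaussian moments, 𝔼ν_c(f′)^j ≤ (C√j)^j. ∎

Put $K=C_0m^5\sigma^{-1}\sum_i\sqrt{d_i}$, with C₀ a large absolute constant. In particular Kr₀ ≥ 1.

**Lemma 7.** Let Q be in case 3 of the test. Put ι = 1 if the index ∗ is active and ι = 0 otherwise; this does not depend on f. Then

$$\mathbb P(Q\text{ fails})\le(Kr)^{m-\iota}.$$

*Proof.* Let (a_i,b_i) be the coordinates of Section 3.1 for f_i, and put ν_i = ν_c(f_i). Let J = L_Q ∩ {1,…,s}. By (3) and r ≤ r₀,

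$$|a_l|\le Cm\sqrt{d_l}\,r\,\nu_l\qquad(l\in J).\tag{7}$$

Suppose that Q fails and |J| < m−ι. There is a unit vector λ with |Σ_{L_Q}λ_i∇v_i(c)| < 5m²r ≤ 1/8. Let λ″ be its part on J, and λ′ the rest.

The gradients belonging to λ′ are c and possibly e₀. If e₀ occurs, then |c₀| ≤ 2r. In either case their combination has length at least |λ′|/2. The other gradients have length at most 1, by (3). Hence |λ′|/2 ≤ 1/8 + √m|λ″|.

It follows that |λ″| ≥ 1/(4√m), so |λ_i| ≥ 1/(4m) for some i ∈ J. For this i, the vector ∇v_i(c) lies within 20m³r of the span of the other active gradients. That span contains c and has dimension at most |J|+ι. Choose a subspace N orthogonal to it, of dimension m−ι−|J|. Then

$$|\mathrm{proj}_N b_i|\le Cm^5\sqrt{d_i}\,r\,\nu_i.\tag{8}$$

Now fix J and i, and put t_l = C₀m⁵√d_l·r/σ. The subspace N can be chosen as a measurable function of the f_l with l ∈ J∖{i}. Condition on these forms and apply Lemma 6 to (a_i, proj_N b_i). Then apply it to each remaining a_l. The probability that (7) and (8) both hold is at most

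$$t_i^{\,m-\iota-|J|}\prod_{l\in J}t_l.$$

If instead |J| ≥ m−ι, then (7) holds on some set of m−ι indices. For a given set, this has probability at most ∏t_l.

All these bounds are distinct monomials of degree m−ι in the t_l. Their sum is at most (Σt_l)^{m−ι} = (Kr)^{m−ι}. ∎

Let N_k be the number of members of ℱ of level k. For r ≤ 1/m, the nonempty cubes lie in the shell ||x|−1| ≤ 2r, whose volume is at most Cmr. Those with ι = 1 also satisfy |x₀| ≤ 2r, and occupy volume at most Cmr². Each cube has volume (r/m)^m. For r > 1/m there are only m^{O(m)} cubes in all.

Lemma 7, together with Kr ≥ 1 for r > r₀, therefore gives

$$N_k\le A\,2^{kn},\qquad\mathbb EN_k\le A\,K^{n+1}2^{-k},\qquad A=m^{O(m)}.$$

Summing the smaller bound at each level yields

$$\mathbb E|\mathcal F|\le4AK^n.\tag{9}$$

In particular, the algorithm halts almost surely.

We also need to allow powers of the depth. For k ≤ j,

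$$\mathbb E\big[N_k\mathbf 1_{N_j>0}\big]\le A^2K^{n+1}\min(2^{-k},2^{kn-j})\le A^2K^{n+1}2^{-j/m}.$$

The last step takes a geometric mean with weights n/m and 1/m. If k* = j+1, then N_j > 0 and N_k = 0 for all k > j. So for any exponent e = O(m),

$$\mathbb E\big[|\mathcal M|(k^*+2)^e\big]\le7^mA^2K^{n+1}\sum_j(j+1)(j+3)^e2^{-j/m}\le m^{O(m)}K^{n+1}.\tag{10}$$

**Proof of Theorem 1.** Correctness was shown in Section 3. Parts (a) and (b) follow from (6), (9) and (10).

For (c), scale f so that Σ‖f_i‖² = 1, which does not affect the test. The number κ of [BCT] is the maximum of

$$\|f_J\|\,\Big(|f_J(x)|^2+\operatorname{smin}\big(\mathrm{diag}(d_i^{-1/2})\,Df_J(x)|_{x^\perp}\big)^2\Big)^{-1/2}$$

over x ∈ Sⁿ and subtuples f_J of (x₀,f₁,…,f_s) with at most m members.

Suppose Q fails in case 3. Take J = L_Q∖{0}, or m of its members if it has more. By (3), (7) and the bound |c₀| ≤ 2r when ∗ is active, we have |f_J(ĉ)| ≤ (mD)^{O(1)}r‖f_J‖.

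If |J| = m, the smin term vanishes. Otherwise, take the relation Σλ_i∇v_i(c) from the proof of Lemma 7 and project it onto c^⊥. Some i ∈ J has |λ_i| ≥ 1/(4m), and M_i ≤ 256m²D‖f_J‖. So the smin term is also at most (mD)^{O(1)}r‖f_J‖. Hence 2^{k*} ≤ (mD)^{O(1)}κ, and (6) gives (c).

For (d), any n of the forms almost surely have finitely many common zeros on Sⁿ, with expected number 2D^{n/2} [SS]. These zeros must be vertices. They are almost surely distinct for distinct n-tuples. Finally, $2\binom snD^{n/2}\ge2(s\sqrt D/n)^n$. ∎

## 5. An ordering with small Betti numbers

To prove Theorem 2, we order the simplices of 𝒦_Φ so that every initial segment has small Betti numbers. We do this by cutting R₀ recursively into boxes, each of which satisfies (A). Then (F1) applies to the piecewise linear sets inside them.

### 5.1 Nearly critical values

The next lemma is a version of Yomdin's quantitative Sard theorem [Y]. We include a proof to control the dependence on m.

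**Lemma 8.** Let p₁,…,p_k, with k ≤ m, be polynomials of degree at most D. Fix a coordinate j, a number 0 < γ < 1, and an open ball of radius ϱ. Let Y be the set of common zeros in the ball at which the gradients are independent and e_j is at distance less than γ from their span.

Then x_j(Y) is a union of at most (mD)^{O(m)} intervals or points, of total length at most (mD)^{O(m)}γϱ.

*Proof.* Let G₀ and G₁ be the Gram determinants of (∇p_i) and (∇p_i, e_j). Let c be the centre of the ball. Then Y is defined by

$$p=0,\qquad \varrho^2-|x-c|^2>0,\qquad\gamma^2G_0-G_1>0.$$

So (F1) bounds the number of intervals. If k = m, then Y is finite. Assume k < m.

Let P be the product of the two positive polynomials above. Its degree is at most 2mD. By Sard's and Fubini's theorems, there is a ∈ ℝ^m such that, for almost every t, the value t is regular for x_j on Y and log P + a·x is a Morse function on Y_t = Y ∩ {x_j=t}.

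If Y_t is nonempty, this function attains a maximum, because P vanishes on the frontier of Y_t. The maximum gives a nonsingular solution (x,λ,μ) of

$$\nabla P+P\Big(a-\sum\lambda_i\nabla p_i-\mu e_j\Big)=0,\qquad p=0,\qquad x_j=t.$$

As t varies, the nonsingular solutions with x ∈ Y form a smooth curve Γ. Its projection is tangent to Y, so |dx_j| ≤ γΣ_l|dx_l| along Γ.

By Bézout's theorem, Γ crosses any hyperplane x_l = const transversally at most (3mD)^{2m} times. Hence the length of x_j(Y) is at most

$$\int_\Gamma|dx_j|\le\gamma\sum_l\int_\Gamma|dx_l|\le2m\gamma\varrho\,(3mD)^{2m}.\qquad∎$$

### 5.2 Safe cuts

Let R be a box whose longest side has length ρ and direction j. Consider each system of at most m equations consisting of:

- the equations of the affine hull of a face of R, possibly R itself; and
- the equations u_i = 0 for i in a set L containing 0.

On the sphere we may replace u_i by f_i for 1 ≤ i ≤ s, without changing the zeros or the gradients at them. Apply Lemma 8 to each system, in the ball of radius mρ about the centre of R.

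The union of the resulting sets x_j(Y) consists of at most B intervals, of total length at most Bγρ. Here B = (msD)^{O(m)} is independent of γ and R. Call t *safe* if its distance from this union exceeds γρ.

Fix

$$\gamma=\frac1{20B},\qquad\beta_a=(\gamma/8)^a,$$

and let Λ be the least power of two with Λ ≥ 4/β_m. Then Λ = (msD)^{O(m²)}. Build 𝒯 and 𝒦 with this Λ.

We construct a binary tree of boxes with root R₀, each a union of fine cubes. Call R *terminal* if it meets a leaf of ℳ of side at least 4ρ.

A terminal box contains at most Λ^m fine cubes. Indeed, let that leaf have side h. By (∗), no dyadic cube of side h/2 meeting it is split. These cubes cover R, so the fine cubes in R have side at least h/(2Λ) ≥ ρ/Λ.

If R is not terminal, all fine cubes meeting it have side less than 4ρ/Λ. Let η* be the largest power of two not exceeding 4ρ/Λ. Cut R by the hyperplane x_j = t, where t is a safe multiple of η* in the middle third of the longest side. This cuts no fine cube of R.

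Such a t exists. There are at least ρ/(3η*) − 1 candidates, and at most 3Bγρ/η* + B of them are unsafe. The first number is larger, since 3Bγ = 0.15 and ρ/η* ≥ Λ/4 ≥ 160B. By (F2), we find t in time Λ(msD)^{O(m)}.

Any m consecutive cuts shrink the longest side by a factor of at least 3/2. So the tree has depth O(m(k*+2)).

**Lemma 9.** Every box R of the tree satisfies (A).

*Proof.* Let x ∈ W ∩ R lie in a fine cube of side η. Put L = L(x) and δ = 1/Λ, and take v_L as in (4). Multiply v_L by a constant matrix to get a map w for which Dw(x) has orthonormal rows. By (4), this matrix has norm at most 1/(4m³Λη).

For i ∈ L we have |u_i(x)| ≤ |u_i(x)−g_i(x)|. Lemma 5 and the Hessian bound on B_Q therefore give

$$|w(x)|\le\delta\eta,\qquad\|Dw(y)-Dw(x)\|\le\delta\quad\text{for }|y-x|\le\eta.\tag{11}$$

The point x is not on ∂R₀. Let x_{j_1} = t₁, …, x_{j_k} = t_k be the facets of R containing x, in the order in which they were cut. Let R_a be the ancestor at which the a-th of these cuts was made. The first a−1 hyperplanes then define a face of R_a. Put

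$$\Xi_a(y)=(w(y),\,y_{j_1}-t_1,\dots,y_{j_a}-t_a).$$

We show by induction that smin(DΞ_a(x)) ≥ β_a. This holds for a = 0.

Assume it holds for a−1, and let T be the pseudoinverse of DΞ_{a−1}(x). Consider the map y ↦ y − TΞ_{a−1}(y) on the ball of radius η about x in x + im T. By (11), it is a 1/2-contraction that moves x by at most η/2. Its fixed point y satisfies

$$\Xi_{a-1}(y)=0,\qquad\operatorname{smin}(D\Xi_{a-1}(y))\ge\beta_{a-1}/2.$$

Since R_a is not terminal, |y−x| ≤ η < 4ρ(R_a)/Λ ≤ γρ(R_a). So y lies in the ball used for R_a, and |y_{j_a}−t_a| ≤ γρ(R_a). As t_a is safe, e_{j_a} is at distance at least γ from the row space of DΞ_{a−1}(y).

Suppose a matrix A has smin(A) ≥ β, with β ≤ 1, and a unit vector e is at distance at least γ from its row space. If z = Aᵀλ + μe, then |μ| ≤ |z|/γ and |λ| ≤ 2|z|/(γβ). So appending the row e leaves smin at least γβ/3. Using (11) once more,

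$$\operatorname{smin}(D\Xi_a(x))\ge\gamma\beta_{a-1}/6-\delta\ge\beta_a.$$

This completes the induction.

Now let ξ = Σλ_i∇u_i(x), with λ ≠ 0. Write ξ = Dw(x)ᵀλ′, so that |λ′| = |ξ| > 0. The vector P_xξ differs from ξ by a combination of the e_{j_a}. Hence |P_xξ| ≥ β_m|ξ|. By (5), the inner product in (A) is at least |P_xξ|(β_m−δ)|ξ| > 0. ∎

### 5.3 The ordering

Let F be any face of a box of the tree. By Proposition 3, X′ ∩ F is homeomorphic to X ∩ F. So by (F1), 𝒦_Φ(F) has total Betti number at most (msD)^{O(m)} over every field.

List the terminal boxes in depth-first order. Order the simplices of 𝒦_Φ by the first terminal box containing them, and then by dimension. Every initial segment is a subcomplex.

An initial union of terminal boxes is either R₀ or the union of the earlier siblings of the nodes on a path from the root. There are O(m(k*+2)) such siblings. A nonempty intersection of some of them is a face of the deepest one, because each of the others is separated from it by a cutting hyperplane.

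The operation E ↦ 𝒦_Φ(E) commutes with unions and intersections. The Mayer–Vietoris inequality bounds the total Betti number of the union by the sum of those of the intersections of at most m members.

Finally, one terminal box contributes at most (mΛ)^{O(m)} simplices, and each simplex changes the total Betti number by one. So every initial segment has total Betti number at most

$$G=\big(m\Lambda(k^*+2)\big)^{O(m)}\tag{12}$$

over every field.

## 6. Homology in nearly linear time

**Lemma 10.** Suppose a complex of dimension less than m is built by adding N ≥ 2 simplices one at a time. Suppose we know a bound G on the total Betti number of every intermediate complex over every field.

Then its Betti numbers can be computed deterministically in time N(mG log N)^{O(1)}. Its integral homology can be computed by a Las Vegas algorithm in the same expected time.

The first part adapts the annotation method for persistent homology [DFW]. The use of extension rings for small primes follows an idea of Giesbrecht [G].

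*Proof.* Suppose that, in a based free chain complex, the coefficient of e′ in de is a unit. Taking the quotient by the acyclic subcomplex spanned by e and de preserves homology. This *elimination* replaces one boundary matrix by a Schur complement, and deletes a row or a column from its neighbours.

**The sweep.** Over ℚ, maintain a quotient map φ from the current chain complex onto a based complex (V,d), with acyclic kernel. When a simplex τ arrives, add a generator with boundary φ(∂τ). If some d_i now has rank greater than G, perform one elimination in that degree. This lowers that rank by one and leaves the other ranks unchanged. Thus dim V ≤ G + 2m(G+1) throughout.

To evaluate φ on an earlier simplex, apply to its stored image the transition matrices of all later steps. Store the products of these matrices over dyadic time intervals. This takes O(N) matrix products in total, and each evaluation uses O(log N) of the stored products. The final V gives the Betti numbers within the stated time.

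**Randomised sweeps.** Take k = 1 or k = ⌈log₂ 8N⌉, and put T = 16kN. Let ψ be a monic polynomial of degree k whose other coefficients are uniform in {1,…,T}. Put 𝒪 = ℤ[t]/(ψ). A random element of 𝒪 will have its k coefficients uniform in {1,…,T}.

Repeat the sweep over 𝒪⊗ℚ, eliminating at the same times and in the same degrees as before. Before an elimination in degree i, make two changes of basis:

- add random multiples of the other basis vectors of V_i to the first one;
- add random multiples of the other coordinates of V_{i−1} to the first coordinate.

Then pivot on the (1,1) entry. Abandon the sweep if it is not invertible.

**What a completed sweep gives.** The changes of basis lift to unimodular changes of basis of the full complex over 𝒪. In the final bases, the product of the pivots in degree i is the determinant of the eliminated block of ∂_i, and V is obtained by block Schur complements.

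So the product of all pivots lies in 𝒪. Let Δ be the absolute value of its norm, a positive integer. Block elimination is valid over 𝒪[1/Δ]. As a complex of ℤ[1/Δ]-modules, V therefore has homology equal to k copies of H_*⊗ℤ[1/Δ].

Regard all matrices over 𝒪 as integer matrices. Each change of basis, and its inverse, differs from the identity by a matrix of rank at most k and norm at most mG(kT)^{O(k)}. It therefore multiplies the norm of any exterior power by at most exp((log mGN)^{O(1)}). There are at most N changes, and ‖∂_i‖ ≤ N initially. Hence all minors, the number Δ, and the entries of Δ·d are integers with at most ℓ = N(m log GN)^{O(1)} bits.

On the real RAM, division with remainder and the extended gcd of ℓ-bit integers cost O(ℓ) operations, by binary long division and Euclid's algorithm. The Smith form of a matrix of size q with ℓ-bit entries needs (q log ℓ)^{O(1)} such operations on integers of q^{O(1)}ℓ bits, working modulo a multiple of a nonzero minor of maximal size [St]. The part of an integer prime to Δ is found by repeated modular squaring and a gcd.

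Each completed sweep therefore gives the invariant factors of the torsion prime to Δ, within the stated time.

**The number of sweeps.** The first, rational sweep gives such an integer Δ₀, with k = 1. Alternate the two values of k until the integers Δ obtained so far have gcd 1. Taking least common multiples of corresponding invariant factors then gives all the torsion.

Fix a prime p dividing Δ₀. If p > 8N, consider k = 1, so that 𝒪/p is a field. If p ≤ 8N, consider the larger k. At least a fraction 1/(2k) of the monic polynomials of degree k over 𝔽_p are irreducible, and T ≥ 2kp. So 𝒪/p is a field with probability at least 1/(4k). In both cases, a random element takes any given value in 𝒪/p with probability at most 1/(4N).

Suppose 𝒪/p is a field and all earlier pivots are nonzero in it. For each intermediate complex,

$$\operatorname{rank}_{\mathbb Q}\partial_i-\operatorname{rank}_{\mathbb F_p}\partial_i\le\dim H_{i-1}(\,\cdot\,;\mathbb F_p)\le G.$$

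We eliminate only when the remaining rational rank exceeds G. So d_i is nonzero modulo p, and the next pivot is a nonzero polynomial of degree at most two in the random multipliers. By the Schwartz–Zippel argument, it vanishes with probability at most 1/(2N).

There are at most N/2 eliminations. With probability at least 3/4, the sweep is therefore completed with p ∤ Δ.

Thus each pair of sweeps removes p from the gcd with probability Ω(1/log N). Since Δ₀ has at most ℓ prime factors, the expected number of sweeps is O(log N·log ℓ). ∎

**Proof of Theorem 2.** The complex 𝒦_Φ is homotopy equivalent to X. It has N ≤ |ℳ|(mΛ)^{O(m)} simplices, and the tree of boxes has at most 2|ℳ|Λ^m nodes. Build both, and apply Lemma 10 with the bound (12). For a fixed input, the expected time is at most

$$|\Phi|\,(m\Lambda)^{O(m)}\,|\mathcal M|\,(k^*+2)^{O(m)}.$$

Since Λ = (msD)^{O(m²)}, averaging over the input with (10) gives |Φ|(nsD)^{O(n³)}σ^{−(n+1)}. ∎
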